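\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\vol}{vol}

\title{A uniform lower bound for the tau constant of metrized graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the tau constant of every metrized graph $\Gamma$ of total length $\ell(\Gamma)$ satisfies $\tau(\Gamma) > \ell(\Gamma)/485$. This proves the lower bound conjecture of Baker and Rumely. The proof combines a volume argument in the Jacobian torus of $\Gamma$ with a pruning of the edge set, and resembles the plan used in \cite{bmm} for short loops on hyperelliptic surfaces. We also construct planar graphs which show that $1/485$ cannot be replaced by any number greater than $1/198$.
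\end{abstract}

\tableofcontents

\section{Introduction}

A \textit{metrized graph} $\Gamma$ is a finite connected graph with at least one edge, in which every edge $e$ is a segment of some length $L_e>0$. Loops and multiple edges are allowed, and $\ell(\Gamma)=\sum_e L_e$ is the total length. If we read lengths as resistances, then any two points $x,y\in\Gamma$ have an effective resistance $r(x,y)$. The \textit{tau constant} of $\Gamma$ is
\begin{equation}\label{eq:tau}
\tau(\Gamma)=\frac14\int_\Gamma\Big(\frac{\partial}{\partial x}\,r(x,y)\Big)^2dx ,
\end{equation}
a number which does not depend on $y$ (see \cite[Section 14]{br}). It goes back to the capacity pairing of Chinburg and Rumely \cite{cr}, and it is the trace of the inverse of the Laplacian normalized by their canonical measure. For the reduction graph of an algebraic curve it plays a central role in Cinkir's proof of the effective Bogomolov conjecture over function fields \cite{ci1}.

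One always has $\tau(\Gamma)\le\ell(\Gamma)/4$, with equality for trees. For a graph with $n$ edges Baker and Rumely proved that $\tau(\Gamma)\ge \ell(\Gamma)/(16n)$. They conjectured in \cite[Section 14]{br} that there is a universal constant $C>0$ with
\[
\tau(\Gamma)\ge C\cdot\ell(\Gamma)\quad\text{for all metrized graphs }\Gamma .
\]
The conjecture has been studied in a series of papers by Cinkir. It holds if all edges have the same length and all vertices have valence at least three \cite{ci2}. For arbitrary lengths the strongest result known to us is the following one from \cite{ci3}. A graph is called \textit{$\kappa$-edge-connected} if every partition of its vertices into two non-empty sets is crossed by at least $\kappa$ edges.

\begin{thm}[Cinkir]\label{thm:cinkir}
Let $\Gamma$ be a $\kappa$-edge-connected metrized graph, where $\kappa\ge5$. Then
\[
\tau(\Gamma)\ge\frac1{12}\Big(1-\frac4\kappa\Big)^2\ell(\Gamma).
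\]
In particular $\tau(\Gamma)\ge\ell(\Gamma)/300$.
\end{thm}

It is also shown in \cite{ci3} that it would suffice to treat cubic graphs. Their edge connectivity is at most three, so that Theorem \ref{thm:cinkir} does not reach them. In this article we prove the conjecture in full.

\begin{thm}\label{thm:main_intro}
Every metrized graph $\Gamma$ satisfies
\[
\tau(\Gamma)>\frac{\ell(\Gamma)}{485}.
\]
The number $485$ may be replaced by $211$ if $\Gamma$ is $4$-edge-connected, and by $144$ if $\Gamma$ is $5$-edge-connected.
\end{thm}

We deduce this from an inequality between resistances and lengths. For an edge $e$ let $R_e$ be the effective resistance between its endpoints after $e$ has been deleted. Throughout the article we put
\[
C_0=2\pi\exp(1)=17.079\ldots
\]

\begin{thm}\label{thm:sum_intro}
Let $\Gamma$ be a $\kappa$-edge-connected metrized graph, where $\kappa\ge3$. Then
\[
\sum_e (L_e+R_e)\le\frac{\kappa}{\kappa-2}\cdot\frac{C_0}{8}\cdot\big(\ell(\Gamma)-4\tau(\Gamma)\big).
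\]
In particular the sum is smaller than $6.41\cdot\ell(\Gamma)$.
\end{thm}

A single $R_e$ can be of the order of $\ell(\Gamma)$, and yet the bound does not depend on the number of edges. We do not determine the best constant in Theorem \ref{thm:main_intro}, but the next result shows that ours is within a factor of $2.5$ of it.

\begin{thm}\label{thm:upper_intro}
There is a sequence $(\Gamma_k)_{k\ge0}$ of planar cubic metrized graphs with
\[
\limsup_{k\to\infty}\frac{\tau(\Gamma_k)}{\ell(\Gamma_k)}\le\frac1{198}.
\]
\end{thm}

Concerning earlier examples, Cinkir \cite{ci4} showed that hexagonal nets on a torus have ratios approaching $1/108$, and he proposed this number as the best constant. We claim no priority for refuting that value. We recall a recent preprint, for which we lack a precise reference, that does so with cubic graphs on the torus whose ratios tend to $59/7260\approx1/123$.

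Our method resembles that of Buser, Makover and Muetzel \cite{bmm}. They expand disks on the quotient of a hyperelliptic surface in successive steps, and obtain one length bound in each step by comparing areas. They then prune the resulting curves to a non-separating, and hence homologically independent, family, at the cost of a factor of three. This gives estimates for independent vectors in the lattice of the Jacobian. Here the lattice vectors are given from the start, one for each edge, and they must be bounded from below. We compare volumes in the Jacobian and expand ellipsoids in its quotient tori (Section \ref{sec:ellipsoids}). This works for linearly independent vectors only. Section \ref{sec:edges} relates the vectors of the edges to $\tau(\Gamma)$, by means of a formula of de Jong and Shokrieh \cite{js}. In Section \ref{sec:prune} we prune the edges to a non-separating family which carries at least a third of the sum to be estimated, and prove Theorems \ref{thm:main_intro} and \ref{thm:sum_intro}. The examples are constructed in Section \ref{sec:examples}.

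\section{Growing ellipsoids in a flat torus}\label{sec:ellipsoids}

Let $H$ be a Euclidean vector space of dimension $g$ and let $\Lambda\subset H$ be a lattice. The dual lattice $\Lambda^*$ consists of all $v\in H$ with $\langle v,z\rangle\in\Z$ for every $z\in\Lambda$. Let
\[
V=\{x\in H:\ \|x\|\le\|x-z\|\text{ for all }z\in\Lambda\}
\]
be the Voronoi cell, and let $\mu$ be the uniform probability measure on $V$. As $V$ is a fundamental domain, $\mu$ projects to the Haar measure of $H/\Lambda$. The \textit{second moment} of $\Lambda$ is
\[
I(\Lambda)=\int_V\|x\|^2\,d\mu(x).
\]
It is the trace of the positive definite operator $Q$ defined by
\[
\langle u,Qv\rangle=\int_V\langle x,u\rangle\langle x,v\rangle\,d\mu(x).
\]
We denote the eigenvalues of $Q$ by $\sigma_1\ge\dots\ge\sigma_g>0$.

Now let $v_1,\dots,v_n\in\Lambda^*$ be linearly independent, and numbered so that $\|v_1\|\le\dots\le\|v_n\|$. We shall bound $\sum_i\|v_i\|^{-2}$ in $n$ steps, of which the $k$-th deals with the first $k$ vectors. For $k\le n$ put
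\[
\Phi_k:H\to\R^k,\qquad \Phi_k(x)=\big(\langle x,v_1\rangle,\dots,\langle x,v_k\rangle\big).
\]
This map is onto because the $v_i$ are independent, and it sends $\Lambda$ into $\Z^k$. It thus induces a surjective homomorphism $H/\Lambda\to\R^k/\Z^k$, which carries Haar measure to Haar measure. The image of a compact set $A\subset\R^k$ in $\R^k/\Z^k$ has measure at most $\vol(A)$. Hence
\begin{equation}\label{eq:volume}
\mu\{x\in V:\ \Phi_k(x)\in A\}\le\vol(A).
\end{equation}

\noindent\textbf{Step 1:} We let the interval $[-r,r]$ grow until its length equals that of $\R/\Z$, which happens at $r=\frac12$. By \eqref{eq:volume} we have $\mu\{|\Phi_1|>r\}\ge1-2r$, and therefore
\[
\sigma_1\|v_1\|^2\ge\langle v_1,Qv_1\rangle=\int_0^\infty2r\,\mu\{|\Phi_1|>r\}\,dr\ge\int_0^{1/2}2r(1-2r)\,dr=\frac1{12}.
\]
Thus $\|v_1\|^{-2}\le12\sigma_1\le C_0\sigma_1$.

\medskip
\noindent\textbf{Step $\boldsymbol{k}$:} Consider the positive definite matrix
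\[
M_k=\big(\langle v_i,Qv_j\rangle\big)_{i,j\le k}=\int_V\Phi_k\Phi_k^{T}\,d\mu
\]
and the ellipsoids $B_r=\{y\in\R^k: y^TM_k^{-1}y\le r^2\}$. If $\omega_k$ is the volume of the unit ball in $\R^k$, then $\vol(B_r)=\omega_kr^k\sqrt{\det M_k}$. We let $B_r$ grow up to the radius $r_k$ at which it has volume $1$, the volume of $\R^k/\Z^k$. Then $\vol(B_r)=(r/r_k)^k$, and \eqref{eq:volume} gives
\begin{align*}
k=\int_V\Phi_k^TM_k^{-1}\Phi_k\,d\mu&=\int_0^\infty2r\,\mu\{\Phi_k\notin B_r\}\,dr\\
&\ge\int_0^{r_k}2r\Big(1-\frac{r^k}{r_k^k}\Big)dr=\frac{k}{k+2}\,r_k^2 .
\end{align*}
So the growth stops at a radius with $r_k^2\le k+2$.

To estimate $\omega_k=\pi^{k/2}/(k/2)!$ put $u=k/2+1$. Since $2\pi u\ge3\pi>\exp(2)$, Stirling's inequality yields
\[
(k/2)!\ge\sqrt{2\pi}\,u^{u-1/2}\exp(-u)\ge u^{k/2}\exp(-k/2),
\]
so that $\omega_k^2\le\big(C_0/(k+2)\big)^k$. It follows that
\[
1=\omega_k^2\,r_k^{2k}\det M_k\le C_0^k\det M_k .
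\]
On the other hand, let $\xi=v_1\wedge\dots\wedge v_k$. The largest eigenvalue of $\bigwedge^kQ$ is $\sigma_1\cdots\sigma_k$, and so by Hadamard's inequality
\[
\det M_k=\big\langle\xi,({\textstyle\bigwedge^k}Q)\,\xi\big\rangle\le\sigma_1\cdots\sigma_k\,\|v_1\|^2\cdots\|v_k\|^2 .
\]
The outcome of the step is
\begin{equation}\label{eq:stepk}
\prod_{i=1}^k\|v_i\|^{-2}\le\prod_{i=1}^k C_0\sigma_i .
\end{equation}

\noindent\textbf{Termination:} After Step $n$ we pass from products to sums. Write $a_i=\|v_i\|^{-2}$ and $b_i=C_0\sigma_i$ for $i\le n$, and put $a_{n+1}=0$. From $s-1\ge\log s$ and a summation by parts we get
\[
\sum_{i=1}^n(b_i-a_i)\ge\sum_{i=1}^na_i\log\frac{b_i}{a_i}=\sum_{k=1}^n(a_k-a_{k+1})\sum_{i=1}^k\log\frac{b_i}{a_i}.
\]
The sequence $(a_k)_k$ is non-increasing, and the inner sums are non-negative by \eqref{eq:stepk}. Hence $\sum a_i\le\sum b_i\le C_0I(\Lambda)$. We have proved:

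\begin{lem}\label{lem:lattice}
Let $\Lambda$ be a Euclidean lattice and let $v_1,\dots,v_n\in\Lambda^*$ be linearly independent. Then
\[
\sum_{i=1}^n\frac1{\|v_i\|^2}\le C_0\cdot I(\Lambda).
\]
\end{lem}

\noindent\textbf{Note:} The comparison with a ball of equal volume is Zador's bound for quantizers \cite{za}. Volumes of quotient tori were used by Kannan and Lov\'asz \cite{kl} to bound the covering radius from below. The idea of adding such bounds along a chain of quotients is due to Dadush \cite{da}, and Lemma \ref{lem:lattice} is an estimate of his type for the second moment. The passage from products to sums is that of Weyl \cite{we}.

\section{Homology and resistance of edges}\label{sec:edges}

We now attach a dual lattice vector to each edge of a metrized graph $\Gamma$, and examine what its norm says about $\tau(\Gamma)$.

\subsection{The vectors in the Jacobian}

Orient the edges of $\Gamma$. On the real $1$-chains $a=(a_e)_e$ we use the scalar product
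\[
\langle a,b\rangle=\sum_eL_e\,a_eb_e .
\]
Let $H=H_1(\Gamma,\R)$ be the subspace of cycles and let $\Lambda=H_1(\Gamma,\Z)$. Neither changes if an edge is subdivided. The flat torus $H/\Lambda$ is the \textit{Jacobian} of $\Gamma$, and we write $I(\Gamma)=I(\Lambda)$, with $I(\Gamma)=0$ for a tree. We shall use the following result of \cite{js}, where $I(\Gamma)$ is called the tropical moment.

\begin{thm}[de Jong--Shokrieh]\label{thm:js}
Every metrized graph $\Gamma$ satisfies
\[
I(\Gamma)+\tfrac12\,\tau(\Gamma)=\tfrac18\,\ell(\Gamma).
\]
\end{thm}

By Thomson's principle, the resistance $r(x,y)$ between two vertices is the minimum of $\|a\|^2$ over all chains with $\partial a=x-y$. The minimizing chain is the \textit{unit current} from $y$ to $x$, and it is orthogonal to $H$. If $P$ is the orthogonal projection onto $H$, we thus have
\begin{equation}\label{eq:thomson}
r(x,y)=\|a\|^2-\|Pa\|^2\quad\text{whenever }\partial a=x-y .
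\end{equation}

For an edge $e$ we define $v_e\in H$ and $\beta_e\ge0$ by
\[
\langle v_e,z\rangle=z_e\ \text{ for all }z\in H,\qquad \beta_e=\|v_e\|^2 .
\]
Clearly $v_e\in\Lambda^*$. If $F$ is a set of edges, then $\Gamma-F$ is the graph obtained by deleting these edges and keeping all vertices. We call $F$ \textit{non-separating} if $\Gamma-F$ is connected. An edge which separates on its own is a \textit{bridge}.

\begin{lem}\label{lem:vectors}
If $e$ is not a bridge, then $1/\beta_e=L_e+R_e$. If $F$ is non-separating, then the vectors $(v_e)_{e\in F}$ are linearly independent.
\end{lem}

\begin{proof}
By the Cauchy--Schwarz inequality $1/\beta_e$ is the minimum of $\|z\|^2$ over all cycles with $z_e=1$. Such a cycle is the sum of $e$ and a chain in $\Gamma-\{e\}$ which leads from the endpoint of $e$ back to its initial point. So the minimum is $L_e+R_e$.

If $F$ is non-separating, then each $e\in F$ can be closed up by a path in $\Gamma-F$. The resulting cycle $z$ has $\langle v_e,z\rangle=1$, and $\langle v_f,z\rangle=0$ for all other $f\in F$. This implies independence.
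\end{proof}

\subsection{The resistance along an edge}

The next lemma is well known (see \cite{cr}, \cite{br}). We include a proof in our notation.

\begin{lem}\label{lem:parabola}
Fix a vertex $y$ and put $h(x)=r(x,y)$.
\begin{enumerate}
\item[1)] If $J$ is a segment of length $L$ in the edge $e$, with endpoints $x_1$ and $x_2$, then
\begin{equation}\label{eq:segment}
\int_J h'(x)^2\,dx=\frac{(h(x_2)-h(x_1))^2}{L}+\frac{\beta_e^2L^3}{3}.
\end{equation}
\item[2)] If $p\ne y$ is a vertex of valence three which carries no loop, then the three outgoing derivatives of $h$ at $p$ have sum $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p$ be the initial vertex of $e$ and let $j$ be the unit current from $y$ to $p$. Subdivide $e$ at the point $x$ which lies at distance $t$ from $p$ along $e$, and let $s$ be the chain given by the segment from $p$ to $x$. Then $\|s\|^2=t$ and $\langle j,s\rangle=tj_e$. Moreover $Pj=0$, and $Ps=tv_e$ because $\langle s,z\rangle=tz_e$ for all $z\in H$. Applying \eqref{eq:thomson} to $j+s$ we find
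\[
h(x)=h(p)+(1+2j_e)\,t-\beta_et^2 .
\]
Thus $h'$ is affine on $J$ with slope $-2\beta_e$. Splitting it into its mean value and the remainder gives \eqref{eq:segment}.

For 2) orient the three edges away from $p$. As $\partial j=p-y$, the three numbers $j_e$ have sum $-1$. The derivatives $1+2j_e$ therefore have sum $1$.
\end{proof}

\begin{cor}\label{cor:holder}
If $\Gamma$ has no bridge, then
\[
\ell(\Gamma)^3\le12\,\tau(\Gamma)\cdot\Big(\sum_e(L_e+R_e)\Big)^2 .
\]
\end{cor}

\begin{proof}
By \eqref{eq:tau} and \eqref{eq:segment} we have $12\,\tau(\Gamma)\ge\sum_e\beta_e^2L_e^3$. H\"older's inequality gives
\[
\sum_eL_e\le\Big(\sum_e\beta_e^2L_e^3\Big)^{1/3}\Big(\sum_e\beta_e^{-1}\Big)^{2/3},
\]
and we conclude with Lemma \ref{lem:vectors}.
\end{proof}

\subsection{Bridges and separating pairs}

Cuts with one or two edges can be removed without changing the Jacobian. This is the $3$-edge-connectivization of Caporaso and Viviani \cite{cv}. For the corresponding reduction of the conjecture see also \cite{ci3}.

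\begin{lem}\label{lem:reduction}
If $\Gamma$ is not a tree, then there is a $3$-edge-connected metrized graph $\Gamma'$ such that $\ell(\Gamma')\le\ell(\Gamma)$ and
\[
\tau(\Gamma)=\tau(\Gamma')+\tfrac14\big(\ell(\Gamma)-\ell(\Gamma')\big).
\]
\end{lem}

\begin{proof}
Contracting an edge $f$ which is not a loop induces an isomorphism on integral homology, given by forgetting the coordinate $z_f$. If $f$ is a bridge, then $z_f=0$ for all cycles, and the isomorphism is an isometry. If some partition of the vertices is crossed by exactly two edges $e$ and $f$, then $z_e^2=z_f^2$ for all cycles. In this case we contract $f$ and give $e$ the length $L_e+L_f$, and again we obtain an isometry.

Each of the two operations lowers the number of edges and does not increase the total length. After finitely many of them we reach a $3$-edge-connected graph $\Gamma'$, possibly with only one vertex. It has at least one edge, since its homology is not zero. As $I(\Gamma')=I(\Gamma)$, the formula follows from Theorem \ref{thm:js}.
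\end{proof}

\section{Pruning the edge set}\label{sec:prune}

Corollary \ref{cor:holder} involves all edges, whereas Lemma \ref{lem:lattice} applies to independent vectors only. We must therefore discard edges and keep control of what is lost.

\begin{exa}\label{exa:third}
\emph{For a circle which is subdivided into $n$ edges we have $\sum_e(L_e+R_e)=n\cdot\ell(\Gamma)$, and a non-separating set has at most one element. So Theorem \ref{thm:sum_intro} has no analogue for $\kappa=2$. A cubic graph with $n$ edges has $2n/3$ vertices, and a non-separating set has at most $n/3+1$ elements. So for $\kappa=3$ we cannot hope to keep much more than a third of the edges.}
\end{exa}

A third can always be kept, also when the edges are weighted. For $\kappa=3$ this is the fact behind Jaeger's $8$-flow theorem \cite{ja}. We give a direct proof by the greedy algorithm.

\begin{lem}\label{lem:prune}
Let $\Gamma$ be $\kappa$-edge-connected, where $\kappa\ge3$, and let each edge $e$ carry a weight $c(e)\ge0$. Then there is a non-separating set $F$ with
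\[
\sum_{e\in F}c(e)\ge\Big(1-\frac2\kappa\Big)\sum_ec(e).
\]
\end{lem}

\begin{proof}
Number the edges $e_1,\dots,e_n$ so that the weights $c_m=c(e_m)$ are non-increasing.

\medskip
\noindent\textbf{Algorithm:} We begin with $F_0=\emptyset$ and treat the edges in this order. For $e_m$ there are two cases.
\begin{enumerate}
\item \textbf{$F_{m-1}\cup\{e_m\}$ is non-separating:} keep $e_m$ and put $F_m=F_{m-1}\cup\{e_m\}$.
\item \textbf{$F_{m-1}\cup\{e_m\}$ separates:} discard $e_m$ and put $F_m=F_{m-1}$.
\end{enumerate}
Every $F_m$ is non-separating, and we take $F=F_n$. We claim that
\begin{equation}\label{eq:count}
|F_m|\ge\Big(1-\frac2\kappa\Big)m\quad\text{for all }m=1,\dots,n.
\end{equation}
Let $d=m-|F_m|$ be the number of edges discarded so far. We may assume that $d\ge1$. A discarded edge $e_i$ lies on no circuit of $\Gamma-F_{i-1}$, and hence on no circuit of the subgraph $\Gamma-F_m$. So all $d$ of them are bridges of the connected graph $\Gamma-F_m$, and $\Gamma-\{e_1,\dots,e_m\}$ has exactly $d+1\ge2$ components. At least $\kappa$ edges of $\Gamma$ lead out of each component. These edges are among $e_1,\dots,e_m$, and each of them is counted at most twice. Hence $\kappa(d+1)\le2m$, which gives \eqref{eq:count}.

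With $c_{n+1}=0$ we now have
\[
\sum_{e\in F}c(e)=\sum_{m=1}^n(c_m-c_{m+1})\,|F_m|\ge\Big(1-\frac2\kappa\Big)\sum_{m=1}^n(c_m-c_{m+1})\,m ,
\]
and the last sum equals $c_1+\dots+c_n$.
\end{proof}

We arrive at Theorems \ref{thm:sum_intro} and \ref{thm:main_intro} of the introduction.

\begin{thm}\label{thm:sum}
Let $\Gamma$ be a $\kappa$-edge-connected metrized graph, where $\kappa\ge3$. Then
\[
\sum_e (L_e+R_e)\le\frac{\kappa}{\kappa-2}\cdot\frac{C_0}{8}\cdot\big(\ell(\Gamma)-4\tau(\Gamma)\big).
\]
\end{thm}

\begin{cor}\label{cor:main}
Every metrized graph satisfies $\tau(\Gamma)>\ell(\Gamma)/485$. If $\Gamma$ is $4$-edge-connected, then $\tau(\Gamma)>\ell(\Gamma)/211$, and if it is $5$-edge-connected, then $\tau(\Gamma)>\ell(\Gamma)/144$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
The graph has no bridge. Let $F$ be the set given by Lemma \ref{lem:prune} for the weights $c(e)=L_e+R_e$. By Lemma \ref{lem:vectors} we have $c(e)=\|v_e\|^{-2}$, and the vectors $(v_e)_{e\in F}$ are linearly independent elements of $\Lambda^*$. Lemma \ref{lem:lattice} and Theorem \ref{thm:js} give
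\[
\Big(1-\frac2\kappa\Big)\sum_e(L_e+R_e)\le\sum_{e\in F}\frac1{\|v_e\|^2}\le C_0\,I(\Gamma)=\frac{C_0}8\big(\ell(\Gamma)-4\tau(\Gamma)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
First let $\Gamma$ be $\kappa$-edge-connected with $\kappa\ge3$, and put $x=\tau(\Gamma)/\ell(\Gamma)$. We insert Theorem \ref{thm:sum} into Corollary \ref{cor:holder}. As $3C_0^2/16<54.7$, this gives
\[
f(x):=x(1-4x)^2>\frac1{54.7}\Big(1-\frac2\kappa\Big)^2 .
\]
For $\kappa=3,4,5$ the right-hand side exceeds $\frac1{493}$, $\frac1{219}$, $\frac1{152}$, respectively. The function $f$ is increasing on $[0,\frac1{12}]$, and
\[
f\big(\tfrac1{485}\big)=\frac{481^2}{485^3}<\frac1{493},\quad
f\big(\tfrac1{211}\big)=\frac{207^2}{211^3}<\frac1{219},\quad
f\big(\tfrac1{144}\big)=\frac{140^2}{144^3}<\frac1{152}.
\]
Hence $x$ exceeds $\frac1{485}$, $\frac1{211}$, $\frac1{144}$, respectively.

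Now let $\Gamma$ be arbitrary. If it is a tree, then $\tau(\Gamma)=\ell(\Gamma)/4$. Otherwise we take $\Gamma'$ from Lemma \ref{lem:reduction} and obtain
\[
\tau(\Gamma)>\frac{\ell(\Gamma')}{485}+\frac{\ell(\Gamma)-\ell(\Gamma')}{4}\ge\frac{\ell(\Gamma)}{485}.\qedhere
\]
\end{proof}

\section{Graphs with a small tau constant}\label{sec:examples}

In this section we prove Theorem \ref{thm:upper_intro}. The examples are built with the classical star--triangle transformation, which adds length to a graph at little cost in $\tau$. The value $59/7260$ quoted in the introduction appears to arise from one round of this transformation on a hexagonal net. We shall apply it on many scales in succession.

Let $\Gamma$ be a cubic metrized graph without loops. Let $p$ be a vertex whose edges $e_1,e_2,e_3$ are longer than some $t>0$, and orient them away from $p$. We write $v_i$ and $\beta_i$ for $v_{e_i}$ and $\beta_{e_i}$, and put $B_p=\beta_1+\beta_2+\beta_3$. Let $p_i$ be the point at distance $t$ from $p$ along $e_i$. We remove the three legs from $p$ to the points $p_i$ and join these points by a triangle with sides of length $3t$. The new graph $\widetilde\Gamma$ is again cubic and without loops, and $\ell(\widetilde\Gamma)=\ell(\Gamma)+6t$. Its edges outside the triangle correspond to the edges of $\Gamma$ and will be called the old edges. As is well known, the resistance between any two points of the old edges is the same in both graphs.

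\begin{lem}\label{lem:triangle}
The numbers $\beta_e$ of the old edges are the same in $\widetilde\Gamma$ as in $\Gamma$. Those of the three new edges have sum $\frac1{3t}+\frac13B_p$. Furthermore,
\[
\tau(\widetilde\Gamma)\le\tau(\Gamma)+\tfrac13\,t^2B_p .
\]
\end{lem}

\begin{proof}
Let $z$ be a cycle of $\Gamma$ with the values $z_i$ on the edges $e_i$. Then $z_1+z_2+z_3=0$, which shows that $v_1+v_2+v_3=0$. Let $\tilde z$ be the chain in $\widetilde\Gamma$ which equals $z$ on the old edges and has the value $(z_j-z_i)/3$ on the side from $p_i$ to $p_j$. This is a cycle. It has the same norm as $z$, because $\sum_{i<j}(z_i-z_j)^2=3\sum_iz_i^2$. It is orthogonal to the cycle $w$ which runs once around the triangle, and $\|w\|^2=9t$. By a dimension count, the cycles $\tilde z$ and $w$ span $H_1(\widetilde\Gamma,\R)$.

We compute the norms of the coordinate functionals in this orthogonal decomposition. Since $w$ vanishes on the old edges, their numbers $\beta_e$ do not change. For the side $p_ip_j$, where $\{i,j,k\}=\{1,2,3\}$, the parallelogram law gives
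\begin{equation}\label{eq:side}
\beta_{ij}=\frac1{9t}+\frac{\|v_i-v_j\|^2}{9}=\frac1{9t}+\frac{2B_p-3\beta_k}{9}.
\end{equation}
Summing over the three sides proves the second statement.

For the last statement fix a vertex $y\neq p$ of $\Gamma$ and put $h=r(\cdot,y)$. On the old edges this function is the same in both graphs. In \eqref{eq:tau} we therefore only have to compare the three legs with the three sides. Write
\[
m_i=\frac{h(p_i)-h(p)}{t},\qquad b_i=t\beta_i,\qquad b=b_1+b_2+b_3 .
\]
The mean slope $m_i$ is the outgoing derivative at $p$ minus $b_i$. So $m_1+m_2+m_3=1-b$ by Lemma \ref{lem:parabola}. By \eqref{eq:segment} the legs contribute
\[
t\sum_im_i^2+\frac t3\sum_ib_i^2
\]
to $4\tau(\Gamma)$. By \eqref{eq:segment} and \eqref{eq:side} the contribution of the sides to $4\tau(\widetilde\Gamma)$ is
\begin{multline*}
\frac t3\sum_{i<j}(m_i-m_j)^2+\frac t9\sum_k(1+2b-3b_k)^2\\
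=t\sum_im_i^2-\frac t3(1-b)^2+\frac t3(1+2b)+t\sum_ib_i^2 .
\end{multline*}
Taking the difference we obtain
\[
\tau(\widetilde\Gamma)-\tau(\Gamma)=\frac t{12}\Big(4b-b^2+2\sum_ib_i^2\Big).
\]
Finally, $2\langle v_1,v_2\rangle=\beta_3-\beta_1-\beta_2$ implies
\[
b^2-2\sum_ib_i^2=4t^2\big(\|v_1\|^2\|v_2\|^2-\langle v_1,v_2\rangle^2\big)\ge0 .
\]
The difference is thus at most $tb/3=t^2B_p/3$.
\end{proof}

Let $\Gamma_0$ consist of two vertices joined by three edges of length $4$. We obtain $\Gamma_{k+1}$ from $\Gamma_k$ by applying the transformation with $t=3^{-k}$ at all vertices of $\Gamma_k$, one after the other. This is possible because all edges of $\Gamma_k$ have length at least $4\cdot3^{-k}$. Indeed, if this holds for $k$, then in $\Gamma_{k+1}$ the old edges have length at least $2\cdot3^{-k}$ and the new ones have length $3\cdot3^{-k}$. The graph $\Gamma_k$ is planar and cubic, and it has $2\cdot3^k$ vertices. Each round therefore adds $12$ to the total length, so that
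\[
\ell(\Gamma_k)=12(k+1).
\]
Let $S_k$ be the sum of the $\beta_e$ over all edges of $\Gamma_k$. Then $\sum_pB_p=2S_k$, and a transformation at one vertex does not alter $B_p$ at the others. Lemma \ref{lem:triangle} now gives
\[
S_{k+1}=\tfrac53\,S_k+\tfrac23\cdot9^k,\qquad
\tau(\Gamma_{k+1})\le\tau(\Gamma_k)+\tfrac23\cdot9^{-k}S_k .
\]
The numbers $s_k=9^{-k}S_k$ satisfy $s_{k+1}=\frac5{27}s_k+\frac2{27}$, and so they converge to $\frac1{11}$. Hence $\limsup_k\tau(\Gamma_k)/k\le\frac2{33}$. Dividing by $12$ we obtain Theorem \ref{thm:upper_intro}. Together with Corollary \ref{cor:main} this locates the best constant in the conjecture of Baker and Rumely:

\begin{cor}
The infimum of $\tau(\Gamma)/\ell(\Gamma)$ over all metrized graphs satisfies
\[
\frac1{485}\le\inf_\Gamma\frac{\tau(\Gamma)}{\ell(\Gamma)}\le\frac1{198}.
\]
\end{cor}

\end{document}
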